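\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title{Representing the free group factor\\ by polygonal complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give a geometric condition on a compact nonpositively curved polygonal complex, with hyperbolic fundamental group $\Gamma$, which implies that $L(\Gamma)$ is a free group factor. It holds for CAT$(-1)$ complexes of volume entropy less than $2$, and for complexes of $p$-gons with links of girth at least $4$ and at most $p-3$ cells along each edge. For a torsion-free uniform lattice in a Bourdon building we obtain the complete answer: $L(\Gamma)$ is a free group factor if and only if the boundary has conformal dimension less than $2$. The proof splits the presentation of $\Gamma$, with $n$ generators and $m$ relators, into a free product $L(\F_n)=L(\Gamma)*L(\F_m)$.
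\end{abstract}
\maketitle

\section{Introduction.}

Free probability has produced many descriptions of the von Neumann algebra of a free group, and one would like to know which other groups give rise to it. Popa and Shlyakhtenko \cite{PS} call an ICC group $\Gamma$ W$^*$-\emph{free} if $L(\Gamma)$ is an interpolated free group factor, and raise the problem of describing these groups. The interpolated factors are now known to be all isomorphic \cite{OAI}. The problem is thus to determine one W$^*$-equivalence class, that of $\F_2$.

The examples in the literature come from splittings over amenable subgroups. Dykema \cite{Dyk} treated free products of amenable groups, and the groups $G_t$ of \cite{PS} are iterated amalgams over finite subgroups. Recently Shlyakhtenko \cite{ShlF} proved that closed orientable surface groups of genus at least $2$ are W$^*$-free, as de la Harpe and Voiculescu had asked \cite{HV}. His proof writes the group as an amalgam over $\mathbb Z$ and shows that the commutator generates a freely complemented subalgebra of $L(\F_2)$.

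We give here a criterion which uses no splitting. In a CAT$(0)$ polygonal complex, a geodesic leaving the centre of a cell branches whenever it meets an edge, and so sweeps out a tree. We say that the complex has \emph{$\ell^2$-walls} if the initial direction can be chosen at random in such a way that the expected number of crossings of an edge is square summable over all edges, with an exponential margin (Definition \ref{def:walls}).

\begin{theorem}\label{main}
Let $\Gamma$ be a torsion-free hyperbolic group acting properly and cocompactly on a \textup{CAT(0)} polygonal complex $X$ with $\ell^2$-walls. Let $\langle a_1,\dots,a_n\mid r_1,\dots,r_m\rangle$ be the presentation of $\Gamma$ given by $X/\Gamma$. Then:

$(i)$ $L(\F_n)=M*A_1*\cdots*A_m$, where $M\cong L(\Gamma)$ and each $A_k$ is unitarily conjugate to $W^*(r_k)$.

$(ii)$ $L(\Gamma)\cong L(\F_n)$. In particular, $\Gamma$ is \textup{W}$^*$-free.
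\end{theorem}

The hypothesis can be checked by counting.

\begin{corollary}\label{examples}
Let a torsion-free group $\Gamma$ act properly and cocompactly, by automorphisms, on a simply connected polygonal complex $X$ in which every edge lies in at least two cells. Then $\Gamma$ is \textup{W}$^*$-free in each of the following cases.

$(a)$ $X$ has an invariant piecewise hyperbolic \textup{CAT}$(-1)$ metric of volume entropy less than $2$.

$(b)$ All cells are $p$-gons, all links have girth at least $4$, and every edge lies in at most $p-3$ cells.

$(c)$ $X$ is a thick Fuchsian building on which $\Gamma$ acts isometrically, and $\sum_w q_w^{-s}=\infty$ for some $s>1$. Here $q_w$ is the number of chambers at Weyl distance $w$ from a given one.
\end{corollary}

For $p\geq5$ and $q\geq3$, Bourdon's building $I_{p,q}$ is the simply connected complex of right-angled hyperbolic $p$-gons whose links are the complete bipartite graph $K_{q,q}$. Its boundary is the Menger curve and has conformal dimension $1+\log(q-1)/\operatorname{arccosh}\frac{p-2}2$ \cite{Bou}. For these buildings the criterion is sharp.

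\begin{corollary}\label{bourdon}
A torsion-free uniform lattice of $I_{p,q}$ is \textup{W}$^*$-free if and only if $q\leq p-2$, that is, if and only if the conformal dimension of the boundary is less than $2$.
\end{corollary}

These lattices are one-ended and do not split over $\mathbb Z$, so the methods recalled above do not apply to them.

To prove Theorem \ref{main}$(i)$ we deform the relators. In Section 2 we construct traces for which each relator equals $\exp(itS)$, with $S$ uniformly distributed on $[-\pi,\pi]$. The value $t=0$ gives $L(\Gamma)*L(\F_m)$, and $t=1$ gives $L(\F_n)$. A wall allows one to change a single relator while preserving Haar measure. In Section 3 we show that $\ell^2$-walls allow one to change all of them at once, and invertibly. Section 4 removes the factor $L(\F_m)$ by a free absorption argument. Section 5 proves the corollaries, and Section 6 discusses what is left open.

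Several ideas are borrowed. Our traces are a nonplanar form of the large $N$ limit of two-dimensional Yang--Mills theory \cite{Lev}. Pushing cells to infinity along dual trees is the method by which planar groups are treed in \cite{CGMT}. Exponentiating divergence-free derivations goes back to \cite{VoiC,ShlL}, and Dabrowski \cite{Dab} studied free stochastic equations driven by $\ell^2$-cocycles. Section 4 adapts to $\Gamma$ the long word argument of \cite{OAI} and uses the approximation criterion of \cite{ShlS}.

\section{A family of traces joining $\Gamma$ to the free group.}

Until the end of Section 4, $X$ is a CAT$(0)$ complex whose cells are convex Euclidean or hyperbolic polygons, and every edge lies in at least two cells. The torsion-free hyperbolic group $\Gamma$ acts on $X$ properly and cocompactly by cellular isometries, hence freely. All auxiliary choices are made equivariantly. We fix a vertex $o$, and write $C$ for constants depending only on these data. We refer to \cite{BH} for CAT$(0)$ geometry.

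\subsection{Walls}
Orient the edges and cells, and choose a \emph{centre} $x_c$ in the interior of each cell $c$. For a unit tangent vector $\theta$ at $x_c$, the \emph{wall} $W(c,\theta)$ is the union of all geodesics leaving $x_c$ in the direction $\theta$. Call $\theta$ \emph{generic} if this wall contains no vertex and no other centre. A point is seen from $x_c$ in only one direction, so all but countably many directions are generic.

A geodesic in a generic wall meets edges transversally and continues into each of the other cells along the edge. By uniqueness of geodesics, the wall is an embedded locally finite tree. It meets each cell other than $c$ in finitely many disjoint chords. It is two-sided, and we coorient it counterclockwise at $x_c$.

Given a vertex or centre $v\neq x_c$, call $\theta$ \emph{outward from $v$} if it is generic and makes an angle at most $\pi/3$ with the prolongation of $[v,x_c]$. Convexity of the distance function then gives
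\begin{equation}\label{outward}
d(v,z)\geq d(v,x_c)+\tfrac12 d(x_c,z),\qquad z\in W(c,\theta).
\end{equation}

\begin{definition}\label{def:walls}
The complex $X$ has \emph{$\ell^2$-walls} if there are equivariantly chosen non-atomic probability measures $\nu_c$ on the circles of directions at the centres, and $\kappa>0$, such that the numbers
$a(c,e)=\int\#(W(c,\theta)\cap e)\,d\nu_c(\theta)$ satisfy
\begin{equation}\label{decay}
\sum_e a(c,e)^2\exp(\kappa\, d(x_c,e))<\infty\qquad\text{for every cell } c.
\end{equation}
\end{definition}

We assume this from now on. An invariant kernel satisfying \eqref{decay} for some $\kappa>0$ will be said to \emph{decay exponentially}. Hyperbolic groups have the rapid decay property \cite{dlH}: convolution by a function supported in the ball of radius $k$ has norm at most a polynomial in $k$ times its $\ell^2$-norm. Hence such a kernel is a bounded operator on $\ell^2$.

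\subsection{Connections}\label{connections}
Let $\widehat X$ be obtained from $X$ by replacing each centre by its circle of directions. Join one vertex of each cell $c$ to its centre by a segment, the \emph{tail} of $c$. The tail ends at a point of the circle, which we still call $x_c$. Let $r_c$ be the counterclockwise loop around the circle based at that point. The edges of $X$ and the tails form a graph $\G$ onto which $\widehat X$ deformation retracts. A chord crossing a tail ends on edges of the same cell, so \eqref{decay} remains true when $e$ runs over the edges of $\G$.

Let $\mathcal A$ be the $*$-algebra freely generated by unitaries $U_e$, indexed by the edges of $\G$, and self-adjoint elements $S_c$. A path $\alpha$ in $\widehat X$ between vertices of $\G$ is homotopic to an edge path, and we write $U_\alpha$ for the corresponding product of the $U_e^{\pm1}$. A family of unitaries $(U_e)$ in a tracial von Neumann algebra is a \emph{connection}. It always comes with elements $S_c$ of norm at most $\pi$, and its \emph{law} is the resulting trace on $\mathcal A$.

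Let $W=W(c,\theta)$ be generic. For $p\in W$, let $\beta_p$ be the path that follows $W$ from $p$ to the circle of $c$, and then turns clockwise to $x_c$. For a path $\alpha$ transverse to $W$ put
\begin{equation}\label{crossing}
\partial_{c,\theta}U_\alpha=i\sum_{p\in\alpha\cap W}\epsilon(p)\,U_{\alpha_p\beta_p}S_cU_{\alpha_p\beta_p}^*\,U_\alpha ,
\end{equation}
where $\alpha_p$ is the part of $\alpha$ up to $p$, and $\epsilon(p)$ is the sign of the crossing. Since $W$ is two-sided and simply connected, the right side depends only on the homotopy class of $\alpha$. Setting $\partial_{c,\theta}S_{c'}=0$ for all $c'$, we get a $*$-derivation of $\mathcal A$ with
\begin{equation}\label{onecell}
\partial_{c,\theta}U_{r_c}=iS_cU_{r_c},\qquad \partial_{c,\theta}U_{r_{c'}}=0\quad(c'\neq c).
\end{equation}

When $\alpha$ is an edge $e$, we turn $\alpha_p\beta_p$ into an edge path $\gamma$. We push each chord to the boundary of its cell, on the side away from the centre, and push the last piece to a boundary arc of $c$ followed by its tail. The path $\gamma$ stays within distance $C$ of the geodesic $[p,x_c]$ and uses each edge at most $C$ times.

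\begin{lemma}\label{avoid}
Each term of $\partial_{c,\theta}U_e$ has the form $iKU_e$ or $iU_eK$, where $K$ is self-adjoint and does not involve $U_e$.
\end{lemma}
\begin{proof}
Let $e$ be an edge of $X$. Cells are convex, so among the cells crossed by the geodesic from $x_c$ to $p$, only the last contains $e$. In that cell, the boundary arc starting at $p$ goes to an endpoint of $e$ and does not return to $e$. Thus $\gamma$ either avoids $e$, or consists of $e$ followed by a path avoiding $e$. If $e$ is a tail, the chord through $p$ separates the centre from the initial vertex of $e$, and $\gamma$ avoids $e$.
\end{proof}

\subsection{A matrix model}
Let $Y\subset X$ be a finite subcomplex, and let $E_Y$ consist of its edges and the tails of its cells. For a cell $c$ of $Y$, define $\partial^Y_{c,\theta}$ by \eqref{crossing}, with $W$ replaced by the component of $x_c$ in $W\cap Y$. This involves only the variables in $E_Y$. Formula \eqref{onecell} and Lemma \ref{avoid} still hold.

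\begin{lemma}\label{matrix}
Haar measure on $U(N)^{E_Y}$ has a disintegration $(m^Y_y)$ over the map $U\mapsto(U_{r_c})_{c\subset Y}$ which is continuous in $y=(y_c)$. Under $m^Y_y$, some of the $U_e$ are independent Haar unitaries, and the others are fixed words in these and in the $y_c$.

Let $I$ be a set of cells of $Y$. For $c\in I$, let $S_c$ be a Hermitian matrix and $\mu_c$ a probability measure on generic directions. The time $s$ flow of $\sum_{c\in I}\int\partial^Y_{c,\theta}\,d\mu_c(\theta)$ carries $m_y^Y$ to $m^Y_{y'}$, where $y'_c=\exp(isS_c)y_c$ for $c\in I$, and $y'_c=y_c$ otherwise.
\end{lemma}
\begin{proof}
If $Y$ has a cell, follow a geodesic of a generic wall from it for as long as it can be continued through cells of $Y$. It stops at an edge $e$ lying in a single cell $c$ of $Y$. With the other variables fixed, $U_e\mapsto U_{r_c}$ is a Haar-preserving bijection, and $U_e$ occurs in no other $U_{r_{c'}}$. Removing $e$ and $c$ and using induction proves the first paragraph.

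By Lemma \ref{avoid} the vector field is divergence-free, so its flow preserves Haar measure. By \eqref{onecell} the flow covers the translation $y\mapsto y'$. It therefore permutes the conditional measures as stated for almost every $y$, and by continuity for every $y$.
\end{proof}

Taking for $\mu_c$ a point mass gives the following fact.
\begin{equation}\label{indep}
\begin{gathered}
\text{If paths $\alpha_1,\dots,\alpha_k$ in $Y$ miss a generic wall $W(c,\theta)$, then}\\
\text{the distribution of $(U_{\alpha_1},\dots,U_{\alpha_k})$ under $m^Y_y$ does not depend on $y_c$.}
\end{gathered}
\end{equation}
Suppose the paths lie in a ball around $o$. By \eqref{outward}, their distribution does not depend on $y_c$ when $x_c$ is outside the ball. Integrating such a $y_c$ against Haar measure removes the constraint at $c$. So the distribution is the same for all large $Y$, and the $m^Y_y$ define a measure $m_y$ on matrix connections on all of $\G$.

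Let the $S_c$ be independent Haar conjugates of a diagonal matrix whose eigenvalues are equally spaced in $(-\pi,\pi)$. Given real numbers $t=(t_c)$, put $y_c=\exp(it_cS_c)$ and sample $U$ from $m_y$. By Lemma \ref{matrix} and Voiculescu's asymptotic freeness theorem \cite{VoiA}, the law of $(U,S)$ converges in probability, as $N\to\infty$, to a trace $\tau_t$ on $\mathcal A$. We write $\tau_0$ and $\tau_1$ when all $t_c$ equal $0$, respectively $1$. These two traces are $\Gamma$-invariant.

\begin{proposition}\label{traces}
$(a)$ Under $\tau_t$, each $S_c$ is uniformly distributed on $[-\pi,\pi]$, and $U_{r_c}=\exp(it_cS_c)$. For a fixed $x\in\mathcal A$, the number $\tau_t(x)$ depends on only finitely many $t_c$.

$(b)$ Let $\mathcal C$ be a finite set of cells, with generic directions $\theta_c$, $c\in\mathcal C$. Let $\cB$ be generated by the $S_{c'}$ with $c'\notin\mathcal C$, and by the $U_\alpha$ with $\alpha$ missing all the walls $W(c,\theta_c)$. Then $\cB$ and the $S_c$, $c\in\mathcal C$, are free under $\tau_t$.

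$(c)$ Under $\tau_1$, the $U_e$ are free Haar unitaries. Under $\tau_0$, the law is that of $U_e=V_xV_y^*$, for $e$ going from $x$ to $y$, where the $V_x$ are Haar unitaries and all the $V_x$ and $S_c$ are free.
\end{proposition}
\begin{proof}
Part $(a)$ follows from the construction. By \eqref{indep}, the matrices $S_c$, $c\in\mathcal C$, are independent of the generators of $\cB$. Asymptotic freeness then gives $(b)$.

By Lemma \ref{matrix}, the limit law of $U$ under $\tau_1$ is unchanged if the $y_c$ are taken to be independent Haar unitaries. In that case the $U_e$ are independent Haar unitaries. When $y=1$, the measure $m_y$ lives on connections with trivial holonomy, as $X$ is simply connected. It is invariant under the gauge transformations $U_e\mapsto V_xU_eV_y^*$, which act transitively on these connections. This proves $(c)$.
\end{proof}

\section{Changing all the relators at once.}

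We will use the following inequality of Voiculescu, in its amalgamated form \cite{Jge}. If elements $x_j$ of a tracial von Neumann algebra are free and centred over a subalgebra, then
\begin{equation}\label{khintchine}
\Big\|\sum_j x_j\Big\|\leq3\Big(\sum_j\|x_j\|^2\Big)^{1/2}.
\end{equation}

\subsection{Fields and their flows}\label{fields}
The next construction will be needed twice, so we describe it in some generality. Let the graph be $\G$ or the $1$-skeleton of $X$. Let $J$ be an invariant set of its vertices, with self-adjoint variables $S_j$, $j\in J$. A \emph{field} is an equivariant family of finite sums with real coefficients
\[
H^j_e=\sum_\gamma m(\gamma)\,U_\gamma S_jU_\gamma^*,\qquad \sum_\gamma|m(\gamma)|\leq a(j,e),
\]
where $a$ decays exponentially. Here $\gamma$ runs over edge paths from the initial vertex of $e$ to $j$ which stay within distance $C$ of a geodesic and use each edge at most $C$ times.

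For finite $I\subset J$, consider the equation $\dot U_e=iH_eU_e$, where $H_e=\sum_{j\in I}H^j_e$ and the $S_j$ are constant. Its right side is Lipschitz for the norm $\sup_e\|\cdot\|$. It thus defines a flow $\Phi^I_s$ on connections in any tracial von Neumann algebra $\cQ$. Each $\Phi_s^I(U)_e$ is a uniform limit of polynomials.

Write a variation of $U_e$ as $\xi_eU_e$, and put $(a\otimes b)\#\xi=a\xi b$. The linearized equation is
\begin{equation}\label{linear}
\dot\xi_e=i[H_e,\xi_e]+i\sum_{e'}T_{e,e'}\#\xi_{e'}.
\end{equation}
Each occurrence of $e'$ in a path $\gamma$ of $H^j_e$, $j\in I$, contributes to $T_{e,e'}$ the term
\begin{equation}\label{jacobian}
\pm m(\gamma)\big(U_{\gamma'}\otimes U_{\gamma'}^*U_\gamma S_jU_\gamma^*-U_\gamma S_jU_\gamma^*U_{\gamma'}\otimes U_{\gamma'}^*\big),
\end{equation}
where $\gamma'$ is the part of $\gamma$ ending at the initial vertex of $e'$. Equation \eqref{linear} also makes sense for $\xi_e$ in the coarse bimodule $L^2(\cQ)\otimes L^2(\cQ)$. There $T_{e,e'}$ acts with its norm in $\cQ\bar\otimes\cQ^{op}$, which we denote by $\|T_{e,e'}\|$.

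Let $\Lambda(e,e')$ be the set of $j\in J$ such that $e'$ occurs in a path of $H^j_e$, and put
\[
K(e,e')=\Big(\sum_{j\in\Lambda(e,e')}a(j,e)^2\exp(\kappa\,d(j,e)/4)\Big)^{1/2}.
\]
Given $j$ and $e$, there are at most $C(1+d(j,e))$ edges $e'$ with $j\in\Lambda(e,e')$, and they satisfy $d(e,e')\leq d(j,e)+C$. Hence $K$ decays exponentially, and is bounded on $\ell^2$.

A \emph{word from $x$ to $y$} is a monomial $U_{\alpha_0}S_{j_1}U_{\alpha_1}\cdots S_{j_k}U_{\alpha_k}$ whose paths go from $x$ to $j_1$, from $j_1$ to $j_2$, and so on, ending at $y$. Let $\cP_{x,y}(U)\subset\cQ$ be the weakly closed span of these words. The form of the equation shows that $\Phi_s^I(U)_\alpha\in\cP_{x,y}(U)$ when $\alpha$ goes from $x$ to $y$.

Finally, let $I_R$ be the set of points of $J$ in the open ball $B(o,R)$.

\begin{proposition}\label{limit}
Let $\mathcal K$ be a set of laws. Assume the following whenever $U$ has law in $\mathcal K$.

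\textup{(F1)} $\Phi^I_s(U)$ has law in $\mathcal K$, for all finite $I$ and all $s$.

\textup{(F2)} $\|T_{e,e'}\|\leq CK(e,e')$ at $U$, for all finite $I$.

\textup{(F3)} Let $I=I_R$ and $e_0\subset B(o,R)$. For $j\notin I$, let $Z_j$ be the derivative of $\Phi^I_s(\cdot)_{e_0}$ at $U$ in the direction $(iH^j_eU_e)_e$. Then the $Z_j$ are orthogonal in $L^2(\cQ)$. Moreover $\|Z_j\|_2\leq\pi\|\xi_{e_0}(s)\|$, for some solution $\xi$ of \eqref{linear} in the coarse bimodule with $\|\xi_e(0)\|\leq a(j,e)$.

Then, for $U$ with law in $\mathcal K$, the net $\Phi_1^I(U)$ converges edgewise in $\|\cdot\|_2$ to a connection $U'$ as $I$ increases to $J$. We have $\cP_{x,y}(U')=\cP_{x,y}(U)$ for all $x,y$.
\end{proposition}
\begin{proof}
The term $i[H_e,\cdot]$ in \eqref{linear} generates isometries. By (F1) and (F2), for $|s|\leq1$ the Dyson series for $\xi$ is dominated term by term by that of $G=\exp(CK)$. Thus
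\[
\|Z_j\|_2\leq\pi\sum_eG(e_0,e)\,a(j,e).
\]
The right side does not depend on $R$, $s$ or $U$. It is square summable in $j$, because $G$ and $a$ are bounded on $\ell^2$. By orthogonality, every finite sum of the $Z_j$ with $j\notin I_R$ has $L^2$-norm at most a number $\varepsilon_R$, which tends to $0$ as $R\to\infty$.

Let $I=I_R$, let $I'\supset I$ be finite, and put $U_s=\Phi^{I'}_s(U)$. The $s$-derivatives of $\Phi^I_{1-s}(U_s)_{e_0}$ and of $\Phi^I_{-s}(U_s)_{e_0}$ are both of the form $\sum_{j\in I'\setminus I}Z_j$, computed at $U_s$. Integrating over $[0,1]$ gives
\[
\|\Phi_1^{I'}(U)_{e_0}-\Phi_1^I(U)_{e_0}\|_2\leq\varepsilon_R,\qquad
\|\Phi^I_{-1}(\Phi_1^{I'}(U))_{e_0}-U_{e_0}\|_2\leq\varepsilon_R .
\]
The first inequality proves convergence, and hence $\cP_{x,y}(U')\subset\cP_{x,y}(U)$. Letting $I'$ increase in the second gives $\|\Phi^{I_R}_{-1}(U')_{e_0}-U_{e_0}\|_2\leq\varepsilon_R$. This proves the opposite inclusion.
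\end{proof}

\subsection{Passing to the quotient by $\Gamma$}\label{quotient}
If $\tau$ is an invariant law, $\Gamma$ acts on its GNS algebra $\cP$. We define
\[
P(\tau)=\overline{\operatorname{span}}\,\bigcup_{g\in\Gamma}\cP_{o,go}(U)\,u_g\ \subset\ \cP\rtimes\Gamma .
\]
This is a von Neumann subalgebra. In Proposition \ref{limit} the limit is taken over all finite sets $I$, so $U'$ is equivariant when $U$ is. If $U$ has the invariant law $\tau$ and $U'$ has law $\tau'$, substitution of $U'$ for the generators is therefore an equivariant isomorphism of GNS algebras. It induces a trace-preserving isomorphism $P(\tau')\to P(\tau)$.

\begin{lemma}\label{verify}
Let $J$ be the set of centres, and define a field by $iH^c_eU_e=\int\partial_{c,\theta}U_e\,d\nu_c(\theta)$. Then \textup{(F1)--(F3)} hold for $\mathcal K=\{\tau_t\}_t$. More precisely, $\Phi^I_s$ carries the law $\tau_t$ to $\tau_{t+s1_I}$.
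\end{lemma}
\begin{proof}
\emph{Condition \textup{(F1)}.} Let $B$ be an open ball containing $I$. Let $\Pi_B$ be the groupoid of homotopy classes in $\widehat X$ of paths in $B$ joining vertices of $\G$. It is finitely generated, since $B$ meets finitely many cells, each in a convex set. If $\alpha$ lies in $B$ and $c\in I$, all paths in \eqref{crossing} lie in $B$ by convexity. So along $\Phi^I$ the $U_\alpha$, $\alpha\in\Pi_B$, satisfy a closed finite system of equations. The derivations $\partial^Y_{c,\theta}$ give the same system when $Y\supset B$. Lemma \ref{matrix} now gives the asserted change of law for matrices. It passes to the limit because the flow is a uniform limit of polynomials.

\emph{A remark on arcs.} Under $\tau_t$, the unitary $U_{r_c}$ commutes with $S_c$. So $U_\gamma S_cU_\gamma^*$ is unchanged if the final arc of $\beta_p$ is replaced by the complementary arc of the circle. Whenever a direction $\theta_c$ has been chosen, we use the arc which avoids it.

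\emph{Condition \textup{(F2)}.} Let $v$ be the initial vertex of $e$, and let $\rho=d(v,e')+C_1$ with $C_1$ a large constant. The centres in $\Lambda(e,e')$ at distance at most $\rho$ from $v$ are within bounded distance of $e'$. There are boundedly many of them, so they contribute at most $CK(e,e')$.

Fix $\eta>0$ smaller than the longest edge, and such that distinct centres are more than $6\eta$ apart. Divide the remaining cells of $I\cap\Lambda(e,e')$ into shells
\[
\mathcal C=\{c: r<d(v,x_c)\leq r+\eta\},\qquad r=\rho,\ \rho+\eta,\ \rho+2\eta,\dots
\]
For each $c\in\mathcal C$ choose $\theta_c$ outward from $v$. Consider the paths $\gamma$ and $\gamma'^{-1}\gamma$ in a term \eqref{jacobian} belonging to $c'\in\mathcal C$. Each is homotopic to a path which stays in $B(v,r)$ until it joins a geodesic $[p,x_{c'}]$ with $p\in e$, and then follows it to the circle of $c'$.

We claim that these paths miss $W(c,\theta_c)$ for every $c\in\mathcal C$. The distance to $v$ is convex along $[p,x_{c'}]$. If $C_1$ is large, its slope is at least $1/4$ once it has reached $r$. So the part of the path outside $B(v,r)$ is within $4\eta$ of $x_{c'}$. By \eqref{outward}, the points of $W(c,\theta_c)$ at distance at most $r+\eta$ from $v$ are outside $B(v,r)$ and within $2\eta$ of $x_c$. An intersection thus forces $c=c'$. In that case the geodesic is closer to $v$ than $x_c$ is, the wall is farther, and the final arc avoids $\theta_c$. This proves the claim.

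Let $\cB$ be as in Proposition \ref{traces}$(b)$. The first halves of the terms \eqref{jacobian} belonging to $c$ add up to an element of $\cQ\otimes(\cB S_c\cB)^{op}$ of norm at most $Ca(c,e)$. As $c$ runs over $\mathcal C$, these elements are free and centred over $\cQ\bar\otimes\cB^{op}$. The second halves are symmetric. By \eqref{khintchine}, the shell contributes at most $C(\sum_{c\in\mathcal C}a(c,e)^2)^{1/2}$. Summing over the shells and applying Cauchy--Schwarz gives (F2).

\emph{Condition \textup{(F3)}.} Let $B=B(o,R)$ and $j\notin I_R$. Choose $\theta_j$ outward from $o$, and let $\cB_j$ be the algebra of Proposition \ref{traces}$(b)$ for $\mathcal C=\{j\}$. By \eqref{outward}, the wall $W(j,\theta_j)$ misses $B$ and all geodesics from $B$ to $x_j$. So the closed system on $\Pi_B$, and its linearization, have coefficients in $\cB_j$. Also $\partial_{j,\theta}U_\alpha\in\operatorname{span}\cB_jS_j\cB_j$ for $\alpha\in\Pi_B$, by the remark on arcs.

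In \eqref{crossing}, with the arcs just chosen, replace the letter $S_j$ by $1\otimes1$, and integrate over $\theta$. This gives a tangent vector $\xi(0)$ in the coarse bimodule, with $\|\xi_e(0)\|\leq a(j,e)$. Its values on $\Pi_B$ lie in $\cB_j\otimes\cB_j$. Solving the finite linear system, we find that $\xi_{e_0}(s)$ lies in the closure of $\cB_j\otimes\cB_j$, and
\[
Z_j=\big(\xi_{e_0}(s)\#S_j\big)\,\Phi_s^I(U)_{e_0}.
\]
Since $S_j$ is centred and free from $\cB_j$, we get $\|Z_j\|_2\leq\pi\|\xi_{e_0}(s)\|$ and $Z_j\perp\cB_j$.

Finally, let $j'\neq j$ be outside $I_R$, with $d(o,x_{j'})\leq d(o,x_j)$. The paths which occur in $Z_{j'}$ lie in the closed ball of radius $d(o,x_j)$ and avoid the circle of $j$. They therefore miss $W(j,\theta_j)$. Hence $Z_{j'}\in\cB_j$, and $Z_{j'}\perp Z_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(i)$]
Let $U$ have law $\tau_0$. By Lemma \ref{verify} and Proposition \ref{traces}$(a)$, the limit $U'$ has law $\tau_1$. So \S\ref{quotient} gives an isomorphism $\Theta:P(\tau_1)\to P(\tau_0)$.

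Under $\tau_1$, the elements $U_\alpha u_g$, with $\alpha$ a path from $o$ to $go$, form a copy of $\pi_1(\G/\Gamma)=\F_n$ with its regular trace. They generate $P(\tau_1)$, since $S_c=-i\log U_{r_c}$. Thus $P(\tau_1)=L(\F_n)$. The relator $r_k$ is $U_{\alpha_k}U_{r_{c_k}}U_{\alpha_k}^*$, where $c_1,\dots,c_m$ represent the orbits of cells and $\alpha_k$ goes from $o$ to $x_{c_k}$.

Under $\tau_0$, conjugate by $V_o^*$. Then $U_\alpha u_g$ becomes $u_g$, and $T_k=U_{\alpha_k}S_{c_k}U_{\alpha_k}^*$ becomes $V_{x_{c_k}}^*S_{c_k}V_{x_{c_k}}$. The translates of the latter elements are all free. Hence
\[
P(\tau_0)=L(\Gamma)*W^*(T_1)*\cdots*W^*(T_m).
\]
Finally, $\Theta(r_k)=U'_{\alpha_k}\exp(iS_{c_k})U'^*_{\alpha_k}$ is conjugate to $\exp(iT_k)$ by the unitary $U'_{\alpha_k}U_{\alpha_k}^*\in P(\tau_0)$.
\end{proof}

\section{Free absorption for $L(\Gamma)$.}

In this section $M=L(\Gamma)$, and $\Sigma$ is a finite symmetric generating set. Distinct generic directions at a centre give diverging rays in $X$, so $\Gamma$ is non-elementary.

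A closed real $1$-cochain $\omega\in\ell^2$ on $X$ defines a cocycle $c_\omega:\Gamma\to\ell^2\Gamma$. Its value $c_\omega(g)(y)$ is the sum of $\omega$ along a path from $y^{-1}o$ to $y^{-1}go$. Every real cocycle $c$ arises in this way. Indeed, take $\omega=df$, where $f(gx)=c(g)(1)$ for $x$ in a set of representatives of the vertex orbits containing $o$.

\begin{lemma}\label{cocycles}
The exponentially decaying closed cochains are dense among the closed $\ell^2$-cochains. Moreover $\beta_1^{(2)}(\Gamma)\geq1$.
\end{lemma}
\begin{proof}
Let $\omega_c(e)$ be the signed number of crossings of $e$ by $W(c,\theta)$, integrated against $\nu_c$. Then $|\omega_c(e)|\leq a(c,e)$ and $d\omega_c=\delta_c$. So $h:\delta_c\mapsto\omega_c$ is a bounded right inverse of $d$. The projection $1-hd$ onto closed cochains sends finitely supported cochains to exponentially decaying ones. This proves density. It also shows that $\beta_2^{(2)}(\Gamma)=0$, so that $\beta_1^{(2)}(\Gamma)=-\chi(X/\Gamma)$ is an integer.

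Fix $c$, and let $\nu',\nu''$ be the normalized restrictions of $\nu_c$ to two disjoint arcs of positive measure. Let $F$ be a primitive of $\nu'-\nu''$ on the circle. It is continuous and not constant. For a vertex $x$ put $f(x)=F(\theta_x)$, where $\theta_x$ is the direction of $x$ seen from $x_c$. Then $|df(e)|\leq Ca(c,e)$, so $df\in\ell^2$. If $\beta_1^{(2)}(\Gamma)=0$, nonamenability implies that $f$ tends to a constant at infinity. But every generic wall $W(c,\theta)$ contains a ray, and $f$ tends to $F(\theta)$ on the vertices of the cells it crosses. Hence $\beta_1^{(2)}(\Gamma)>0$.
\end{proof}

\begin{lemma}\label{longword}
For every $\varepsilon>0$ there are $w\in\Gamma$ and an exponentially decaying closed real cochain $\omega$ such that $\|c_\omega(w)-\delta_1\|_2<\varepsilon$, and $\|c_\omega(s)\|_2<\varepsilon$ for all $s\in\Sigma$.
\end{lemma}
\begin{proof}
View cocycles as elements of $(\ell^2\Gamma)^\Sigma$. Let $Q\in M_\Sigma(M)$ be the projection onto the harmonic cocycles, those with $\sum_sc(s)=0$. Its non-normalized trace is $\beta=\beta_1^{(2)}(\Gamma)\geq1$. The rows of $Q$ are the values $b(s)$ of a cocycle $b:\Gamma\to M_{1\times\Sigma}(M)$. Since $\sum_sb(s)=0$ and $\sum_sb(s)^*b(s)=Q$, the average of $b(x)^*b(x)$ over all words $x$ of length $\ell$ in $\Sigma$ is $\ell Q/|\Sigma|$.

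It is enough to show that for all $D,\delta>0$ there is $w$ such that
\begin{equation}\label{large}
\tau\big(1_{[D,\infty)}(b(w)b(w)^*)\big)\geq1-3\delta .
\end{equation}
Indeed, put $\phi(\lambda)=\lambda^{-1}1_{[D,\infty)}(\lambda)$ and $c(g)=b(g)b(w)^*\phi(b(w)b(w)^*)$. Then $\|c(w)-1\|_2^2\leq3\delta$ and $\|c(s)\|_2^2\leq1/D$. We take the real part of $c$ and apply Lemma \ref{cocycles}.

Let $\langle h\rangle$ be a maximal cyclic subgroup of $\Gamma$, and let $g\notin\langle h\rangle$. The row $\zeta=(u_h-1)^{-1}b(h)$ consists of operators affiliated with $M$, and $b(h^k)=(u_h^k-1)\zeta$ for all $k$. Choose a projection $P\in M_\Sigma(M)$ such that $\zeta P$ is bounded and $1-P$ has non-normalized trace less than $\delta$.

Let $x_1,\dots,x_N$ list all words of length $\ell$, each repeated $L$ times. Put
\[
z_j=h^{jk}gh^{jk},\qquad p_j=z_1x_1\cdots x_{j-1}z_j,\qquad w=p_Nx_N .
\]
The subgroup $\langle h\rangle$ is malnormal. A product $g_0h^{k_1}g_1\cdots h^{k_r}g_r$, with $r\geq1$ and $g_1,\dots,g_{r-1}\notin\langle h\rangle$, is nontrivial when all $|k_i|$ are large \cite{Ols}. It follows that every nontrivial element of $\Gamma*\F_N$ has nontrivial image in $\Gamma$ for large $k$, when the generators are sent to the $z_j$. So, as $k\to\infty$, the $u_{p_j}$ become free Haar unitaries, free from $M$.

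The cocycle identity gives $b(w)=Y+R$, where
\[
Y=\sum_ju_{p_j}b(x_j),\qquad R=\sum_ju_{p_jz_j^{-1}}b(z_j).
\]
On expanding $b(z_j)$, the row $RP$ becomes a sum of five expressions $\sum_ju_{q_j}B$. In each of them $B$ is $\pm\zeta P$ or $b(g)P$, and $q_i^{-1}q_j$ leaves every finite set as $k\to\infty$, for $i\neq j$. Hence $\|RP\|_2\leq C_\delta\sqrt N$ for large $k$, where $C_\delta$ does not depend on $\ell$ or $L$.

In the limit $k\to\infty$, the summands of $Y$ are free and centred over $M$. By the operator-valued free central limit theorem \cite{Spe}, as $L\to\infty$ the row $(|\Sigma|/\ell N)^{1/2}Y$ converges in distribution to $\mathsf cQ$. Here $\mathsf c$ is a row of free circular elements, free from $M$. The element $\mathsf cQ\mathsf c^*$ has the free Poisson law of rate $\beta\geq1$, which has no atom at $0$. So there is $\lambda>0$, depending only on $\beta$ and $\delta$, such that $YY^*\geq\lambda\ell N/|\Sigma|$ outside a spectral projection of trace less than $\delta$. This holds when $L$, and then $k$, are large.

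The operator $Y(1-P)$ has rank less than $\delta$. Outside trace $\delta$, the singular values of $RP$ are at most $C_\delta\sqrt{N/\delta}$. By the minimax principle, outside trace $3\delta$ the singular values of $b(w)P$, hence those of $b(w)$, are at least
\[
\sqrt N\big(\sqrt{\lambda\ell/|\Sigma|}-C_\delta/\sqrt\delta\big).
\]
Choosing $\ell$ large at the outset gives \eqref{large}.
\end{proof}

\begin{theorem}\label{absorb}
$L(\Gamma)\cong L(\Gamma)*L(\mathbb Z)$.
\end{theorem}
\begin{proof}
We use \cite[Proposition 1.1]{ShlS}, which says the following for an inclusion $M\subset\widetilde M$ of separable tracial von Neumann algebras. Suppose that for every finite $F\subset M$, every $x\in\widetilde M$ and every $\varepsilon>0$, there is a trace-preserving automorphism $\alpha$ of $\widetilde M$ which moves $F$ by less than $\varepsilon$ and brings $\alpha(M)$ within $\varepsilon$ of $x$, both in $\|\cdot\|_2$. Then $M\cong\widetilde M$.

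Take $\widetilde M=M*W^*(z)$, with $z$ a Haar unitary. By polynomial approximation, it is enough to find, for each $\varepsilon>0$, an element $w\in\Gamma$ and an automorphism $\alpha$ with
\begin{equation}\label{capture}
\|\alpha(u_w)-z\|\leq3\pi\varepsilon,\qquad\|\alpha(u_s)-u_s\|\leq3\pi\varepsilon\quad(s\in\Sigma).
\end{equation}
Let $w$ and $\omega$ be given by Lemma \ref{longword}. As in \cite{OAI}, write $zu_w^{-1}=\exp(iS)$ with $S$ uniformly distributed on $[-\pi,\pi]$. Then $\widetilde M=M*W^*(S)$.

We apply \S\ref{fields} to the $1$-skeleton of $X$, with $J=\Gamma o$. For $j=yo$ let $\omega_j$ be the translate of $\omega$ by $y$. Put $H^j_e=\omega_j(e)U_\gamma S_jU_\gamma^*$, where $\gamma$ is an embedded edge path following a geodesic from $e$ to $j$. Let $\tau$ be the law of $U_e=V_xV_y^*$, where the $V_x$ are Haar unitaries, the $S_j$ are copies of $S$, and all of them are free. As in the proof of Theorem \ref{main}$(i)$, we have $P(\tau)=M*W^*(S)$. Here $u_g\in M$ corresponds to $U_{[o,go]}u_g$, and $S$ to $S_o$.

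We check (F1)--(F3) for $\mathcal K=\{\tau\}$. Write $\omega_j=df_j$ with $f_j(j)=0$. The flow $\Phi^I$ is induced by
\[
\dot V_x=-i\sum_{j\in I}f_j(x)\,V_xV_j^*S_jV_j .
\]
This is a closed system on any finite set of vertices containing $I$. For matrices it is divergence-free, because $f_j(j)=0$. Asymptotic freeness gives (F1). Each $S_j$ is centred and free from the algebra generated by all the $U_e$ and the other $S_{j'}$. So (F2) follows at once from \eqref{khintchine}. The proof of (F3) in Lemma \ref{verify} applies with this algebra in place of $\cB_j$.

By \S\ref{quotient}, the limit $U'$ defines an automorphism $\alpha$ of $P(\tau)=\widetilde M$. Along $\Phi^I$ we have
\[
\dot U_{[o,go]}=i\Big(\sum_{yo\in I}c_\omega(g)(y)\,U_{[o,yo]}S_{yo}U_{[o,yo]}^*\Big)U_{[o,go]}.
\]
By \eqref{khintchine}, the sum in parentheses has norm at most $3\pi\varepsilon$ when $g\in\Sigma$. When $g=w$ and $o\in I$, it is within $3\pi\varepsilon$ of $S_o$. Integrating over $[0,1]$ and letting $I$ increase gives \eqref{capture}, since $\exp(iS)u_w=z$.
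\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(ii)$]
Applying Theorem \ref{absorb} $m$ times, and then part $(i)$, we get $L(\Gamma)\cong L(\Gamma)*L(\F_m)\cong L(\F_n)$.
\end{proof}

\section{Complexes with $\ell^2$-walls.}

\begin{proof}[Proof of Corollary \ref{examples}]
In each case $X$ carries a CAT$(-1)$ metric, so $\Gamma$ is hyperbolic. We only need to find the measures $\nu_c$.

$(a)$ Let $\nu_c$ be normalized Lebesgue measure. The sequence of cells crossed by a generic geodesic unfolds into $\mathbb H^2$. The part of an edge $e$ which is seen from $x_c$ through a given sequence of cells subtends an angle at most its length divided by $\sinh d(x_c,e)$. These parts are disjoint. Hence $a(c,e)\leq C\exp(-d(x_c,e))$, and \eqref{decay} holds when the volume entropy is less than $2-\kappa$.

$(b)$ We have $p\geq5$. Make each cell a regular right-angled hyperbolic $p$-gon. The girth condition makes $X$ a CAT$(-1)$ space. Geodesics from $x_c$ unfold to rays in the tiling of $\mathbb H^2$ by this polygon.

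Call a sequence of adjacent tiles \emph{straight} if it leaves each tile through a side disjoint from the side of entry. A straight sequence has convex union, since at most two of its tiles meet at any vertex. So every infinite straight sequence is followed by a ray from $x_c$. Choose the first side uniformly among $p$, and each later side uniformly among the $p-3$ allowed ones. This defines a non-atomic measure $\nu_c$.

Suppose an edge $e$ of $X$ is reached at the $k$-th crossing of a straight sequence of cells. By convexity, the geodesics from $x_c$ to all interior points of $e$ follow this same sequence. Thus $a(c,e)=p^{-1}(p-3)^{1-k}$. Each edge lies in at most $p-3$ cells, so there are at most $p\,((p-4)(p-3))^{k-1}$ such edges. They contribute at most $((p-4)/(p-3))^{k-1}$ to $\sum_ea(c,e)^2$, and they lie within distance $Ck$ of $x_c$. This gives \eqref{decay}.

$(c)$ Let $\mathsf W$ be the Weyl group, with the weighted word metric $|w|=\log q_w$. Its critical exponent $s_0$ is larger than $1$. Let $\nu_c$ be a Patterson--Sullivan measure for this metric. It lives on $\partial\mathsf W=\partial\mathbb H^2$, which we identify with the directions at $x_c$ in an apartment containing $c$. By the shadow lemma \cite{Coo}, the rays meeting the chamber $w$ have measure at most $Cq_w^{-s_0}$. In particular $\nu_c$ has no atoms.

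The retraction of $X$ onto the apartment, centred at $c$, is isometric on each edge and on each geodesic from $x_c$. Consider an edge of the apartment whose adjacent chamber nearer to $c$ is $w$. It has $q_w$ preimages $e$, and each satisfies $a(c,e)\leq Cq_w^{-s_0}$. The sum in \eqref{decay} is therefore at most $C\sum_wq_w^{1-2s_0+C\kappa}$. This converges for small $\kappa$, because $2s_0-1>s_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bourdon}]
Here $q_w=(q-1)^{\ell(w)}$, with $\ell$ the word length. The Weyl group has growth rate $\lambda>1$, where $\lambda+\lambda^{-1}=p-2$. So $s_0=\log\lambda/\log(q-1)$, and the conformal dimension is $1+1/s_0$. If $q\leq p-2$, then $\lambda>q-1$, and Corollary \ref{examples}$(c)$ applies.

If $q\geq p-1$, the conformal dimension is larger than $2$. Bourdon and Pajot \cite{BP} showed that the first $\ell^r$-cohomology of $I_{p,q}$ vanishes for $r$ below the conformal dimension. Hence $\beta_1^{(2)}(\Gamma)=0$. Cutting each polygon into $p$ squares makes $I_{p,q}$ a CAT$(0)$ cube complex, so $\Gamma$ is residually finite by Agol's theorem \cite{Ago}. An infinite, finitely presented, sofic group with $\beta_1^{(2)}=0$ has a strongly $1$-bounded von Neumann algebra \cite{ShlB}. Free group factors are not strongly $1$-bounded \cite{Jun}.
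\end{proof}

\section{Further remarks}

\subsection{Consequences}
The groups of Theorem \ref{main} are hyperlinear, and their factors inherit every property of $L(\F_2)$. Together with \cite{OAI}, this shows that $L(\Gamma)^t\cong L(\Gamma)$ for all $t>0$. Thus all amplifications of $L(\Gamma)$ are group factors, as is the case for the groups $G_t$ of \cite{PS}. Theorem \ref{main}$(i)$ itself does not use the isomorphism of the free group factors.

\subsection{The threshold}
Corollary \ref{bourdon} shows that the bound $p-3$ in Corollary \ref{examples}$(b)$ cannot be raised to $p-1$. It also suggests asking whether a torsion-free non-elementary hyperbolic group is W$^*$-free exactly when its boundary has conformal dimension less than $2$. We have not proved either implication in this generality. Our argument needs the walls to be trees: a loop in a wall could have nontrivial holonomy, and \eqref{crossing} would then not be well defined.

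\subsection{Torsion and treeability}
We have treated only torsion-free groups. The proof of Lemma \ref{longword} needs $\beta_1^{(2)}(\Gamma)\geq1$, which can fail for lattices with torsion. Two conjectures of \cite{PS} are not decided here: that nonamenable ICC treeable groups are W$^*$-free, and that W$^*$-freeness is preserved by virtual W$^*$-equivalence.

\end{document}
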